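# BOX CROSSING IN THE RANDOM CLUSTER MODEL WITH $q<1$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $q<1$ the random cluster model is not positively associated, so the usual Russo–Seymour–Welsh theory does not apply to it. We show that its conclusion holds anyway. For every $q\in(0,1)$, at the self-dual point of $\mathbb Z^2$, the probability of crossing a rectangle of given shape is bounded away from $0$ and $1$, uniformly in the scale and in the boundary condition. This extends a theorem of Duminil-Copin, Sidoravicius and Tassion for $1\le q<4$. The proof rests on a partial form of positive association that holds for $q<1$ on every finite graph.

## 1. Introduction

Let $G=(V,E)$ be a finite graph, and let $\mathbf P$ be the product measure on $\{0,1\}^E$ under which $e$ is open with probability $p_e\in(0,1)$. The *random cluster measure* with cluster weight $q>0$ is
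$$\phi(\eta)\propto \mathbf P(\eta)\,q^{k(\eta)},$$
where $k(\eta)$ is the number of open clusters. Our general reference is [10].

On $\mathbb Z^2$, every edge will have the self-dual weight
$$p=\frac{\sqrt q}{1+\sqrt q}.$$
A *rectangle* $R$ is a subgraph $[a,b]\times[a',b']$, with boundary $\partial R$, and $\Lambda_n=[-n,n]^2$. A *boundary condition* is a noncrossing partition $\xi$ of $\partial R$. We write $\phi_R^\xi$ for the random cluster measure on $R$ with each block of $\xi$ identified to a point. This covers free, wired and Dobrushin conditions, and any condition induced by a configuration outside $R$. Crossings and circuits are lattice paths and may not use the identifications.

Our main result is:

**THEOREM 1.** *Let $0<q\le1$ and $\rho\ge1$. There is $c=c(q,\rho)>0$ such that the following hold for all $n\ge1$ and all boundary conditions $\xi$.*

(i) *If the side lengths of $R$ lie in $[n,\rho n]$, then*
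$$c\le\phi_R^\xi(R\text{ has an open left–right crossing})\le 1-c.$$

(ii) *Each of the following events has $\phi^\xi_{\Lambda_{2n}}$-probability at least $c$: some open circuit surrounds $\Lambda_n$; no open path joins $\Lambda_n$ to $\partial\Lambda_{2n}$.*

**COROLLARY.** *For $0<q\le 1$ there are $c,C>0$ such that, for all $n$ and $\xi$,*
$$c\,n^{-1}\le\phi^\xi_{\Lambda_n}(0\leftrightarrow\partial\Lambda_n)\le C\,n^{-c}.$$

For $q=1$, Theorem 1 is due to Russo [15] and Seymour and Welsh [17]. Beffara and Duminil-Copin [1] proved crossing estimates for all $q\ge1$ under periodic boundary conditions. Estimates uniform in the boundary condition were obtained by Duminil-Copin, Hongler and Nolin [6] for $q=2$, and by Duminil-Copin, Sidoravicius and Tassion [7] for $1\le q<4$. They fail for $q>4$ [5]. These arguments all use positive association, as does the general theorem of Köhler-Schindler and Tassion [13]. Beffara and Gayet [2] did without it for small perturbations of positively associated models. We know of no earlier proof of box crossing throughout $0<q<1$, for any choice of boundary condition.

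The first task is to find out what remains of positive association when $q<1$. Kahn and Weininger [11] raised this issue for the *fractional fuzzy Potts measure*, in which the clusters receive independent spins, equal to $+1$ with probability $\alpha\in(0,1)$ and $-1$ otherwise. They proved that this measure is positively associated for $q\ge1$, and tentatively conjectured the same for $q<1$. We do not decide that conjecture, but we do show the following. Write $K_x$ for the set of edges in the open cluster of a vertex $x$.

**THEOREM 2.** *Let $G$ be any finite graph, $0<q\le1$, $x\in V$ and $Y\subseteq V$. Then $\{x\leftrightarrow Y\}$ is positively correlated with every increasing function of $K_x$.*

(One cannot replace $\{x\leftrightarrow Y\}$ by an arbitrary increasing event of $K_x$. In the example of [11, Section 3B], with $q$ small, an edge at $x$ is negatively correlated with the event that the whole graph is connected.)

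Theorem 1 also gives box crossing for the fuzzy Potts spins when $q<1$. The probability of a left–right path of $+1$ spins lies in $[\alpha c,\,1-(1-\alpha)c]$, since an open left–right crossing with spin $+1$ provides one, and an open top–bottom crossing with spin $-1$ excludes one.

Section 2 proves Theorem 2, together with two monotonicity lemmas that will replace the FKG inequality. Section 3 proves Theorem 1, and Section 4 lists some questions.

## 2. Proof of Theorem 2

From now on $0<q\le1$. Loops and parallel edges are allowed. Recall that conditioning on the states of some edges gives the random cluster measure on the corresponding minor. We abbreviate $W\cup\{y\}$ to $W+y$, $W\setminus\{y\}$ to $W-y$, and $\{y\}$ to $y$.

For $W\subseteq V$, let $k_W$ be the number of clusters disjoint from $W$, and put
$$Z(W)=\mathbf E\,q^{k_W},\qquad \phi^W(\eta)=\mathbf P(\eta)\,q^{k_W(\eta)}/Z(W).$$
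We say that $W$ is *wired*. If $|W|\le1$, then $\phi^W=\phi$. Under $\phi^W$, the notation $Y\leftrightarrow T$ means that some open path from $Y$ to $T$ has *no interior vertex in $W$*. For $y\notin W$,
$$k_W=k_{W+y}+\mathbf 1\{y\nleftrightarrow W\}.\tag{1}$$

For disjoint $T,U\subseteq V$, let $B(T,U)$ consist of $T$ and the vertices joined to it by open paths in $G[T\cup U]$. Let $K(T,U)$ be the set of open edges with at least one end in $B(T,U)$.

The first lemma says that wiring other vertices makes the cluster of a wired set smaller. The second says that enlarging a wired target makes it easier to hit, even though the measure changes.

**LEMMA 1.** *Let $T\subseteq W\subseteq W'$ and $U\subseteq V\setminus W'$. For every increasing function $f$,*
$$\phi^{W'}[f(K(T,U))]\le\phi^{W}[f(K(T,U))].$$

**LEMMA 2.** *Let $A,Y\subseteq V$, and let $T\subseteq T'$ be disjoint from $A\cup Y$. Then*
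$$\phi^{A\cup T}(Y\leftrightarrow T)\le\phi^{A\cup T'}(Y\leftrightarrow T').$$

Both will come from an expansion of the partition function in terms of more heavily wired ones. It is modeled on a single step of Wilson's algorithm [20] and of the cluster-popping algorithm of Gorodezky and Pak [9].

For disjoint $X,X'\subseteq V$, let $\pi(X,X')$ be the product of $1-p_e$ over the edges between $X$ and $X'$. For disjoint $U,A$, let $Z(U\,|\,A)$ be $Z(A)$ computed in $G[U\cup A]$. Given $A,Y\subseteq V$, define numbers $w_{A,Y}(H)$, for $Y\setminus A\subseteq H\subseteq V\setminus A$, by requiring that
$$Z(U\,|\,A)=\sum_{Y\setminus A\subseteq H\subseteq U}w_{A,Y}(H)\,\pi(Y\cup H,U\setminus H)\,Z(U\setminus H\,|\,A\cup H)\tag{2}$$
whenever $Y\setminus A\subseteq U\subseteq V\setminus A$. The term $H=U$ is just $w_{A,Y}(U)$. So (2) determines these numbers recursively, and $w_{A,Y}(H)$ depends on $G$ only through $G[A\cup H]$.

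**LEMMA 3.** *Let $V$ be the disjoint union of $A$, $T$ and $U$, let $W=A\cup T$, and let $Y\cap T=\emptyset$. Write $K=K(T,U)$, and write $K^X$ for $K$ computed after closing all edges that meet $X$. For every function $f$,*
$$\phi^W[f(K);\,Y\nleftrightarrow T]=\sum_{Y\setminus A\subseteq H\subseteq U}w_{A,Y}(H)\,\pi\big(Y\cup H,V\setminus(A\cup H)\big)\,\frac{Z(W\cup H)}{Z(W)}\,\phi^{W\cup H}[f(K^{Y\cup H})].\tag{3}$$

PROOF. The event $Y\nleftrightarrow T$ says that no edge of $K$ meets $Y$. Fix a value $K_0$ of $K$ with this property. It determines $B=B(T,U)$, and $U_0=U\setminus B$ contains $Y\setminus A$.

The event $K=K_0$ prescribes the states of all edges meeting $B$. Let $m$ be the $\mathbf P$-probability that the edges joining $B$ to $B\cup(A\setminus Y)$ have their prescribed states. Then
$$Z(W)\,\phi^W(K=K_0)=m\,\pi(B,Y\cup U_0)\,Z(U_0\,|\,A).$$
Similarly, if $Y\setminus A\subseteq H\subseteq U_0$, then
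$$Z(W\cup H)\,\phi^{W\cup H}(K^{Y\cup H}=K_0)=m\,\pi(B,U_0\setminus H)\,Z(U_0\setminus H\,|\,A\cup H),$$
while the left side is $0$ if $H$ meets $B$. Now expand $Z(U_0\,|\,A)$ by (2) and use
$$\pi(B,Y\cup U_0)\,\pi(Y\cup H,U_0\setminus H)=\pi(B,U_0\setminus H)\,\pi\big(Y\cup H,V\setminus(A\cup H)\big).$$
This gives (3) for the indicator of $K_0$, which suffices. $\square$

**LEMMA 4.** *All the numbers $w_{A,Y}(H)$ are nonnegative.*

PROOF. Put $\hat w_{A,Y}(H)=w_{A,Y}(H)/\pi(H,A)$. We show by induction on $|H|$ that $\hat w_{A,Y}(H)$ is nonnegative, and that it does not decrease when vertices outside $Y\cup H$ are added to $A$. For $H=\emptyset$ it equals $1$. For $H\neq\emptyset$ we treat three cases in turn.

*Case 1: $Y=\{y\}$ with $y\notin A$.* By (1), applied in $G[U\cup A]$,
$$Z(U\,|\,A)=Z(U-y\,|\,A+y)\,\big[1-(1-q)\,\phi^{A+y}(y\nleftrightarrow A)\big].$$
Expand the first term on the right by (2), with $Y=\{y\}$. Expand the second by (3), with $(\{y\},A,\{y\})$ in the role of $(A,T,Y)$. Since the coefficients in (2) are unique,
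$$w_{A,y}(H)=w_{A+y,y}(H-y)-(1-q)\,\pi(H,A)\,w_{y,y}(H-y).$$
That is, $\hat w_{A,y}(H)=g(A)-(1-q)g(\emptyset)$, where
$$g(A)=\hat w_{A+y,y}(H-y)\,\frac{\pi(H-y,y)}{\pi(y,A)}.$$
By induction $g$ is nonnegative and increasing, and both claims follow.

*Case 2: $Y\cap A=\emptyset$.* If $Y=\emptyset$, then $w_{A,Y}(H)=0$. Otherwise choose $y\in Y$. Apply (2) for $\{y\}$, producing a set $H_1$, and then apply it again for $Y\setminus H_1$. With $H_2=H\setminus H_1$, this gives
$$\hat w_{A,Y}(H)=\sum_{y\in H_1\subseteq H}\hat w_{A,y}(H_1)\,\pi(H_1,H_2)^2\,\hat w_{A\cup H_1,Y\setminus H_1}(H_2).$$
The claims follow from Case 1 and induction.

*Case 3: $Y$ arbitrary.* Under $\mathbf P$, let $X$ be the random set of vertices outside $A$ that are joined to $Y\cap A$ by an open edge. Apply (2) for the set $(Y\setminus A)\cup(X\cap U)$ and average over $X$. This gives
$$w_{A,Y}(H)=\mathbf E\,w_{A,(Y\setminus A)\cup(X\cap H)}(H),$$
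and Case 2 applies. $\square$

PROOF OF LEMMA 1. We use induction on $|V\setminus W|$. Write $F=f(K(T,U))$. It is enough to show $\phi^{W+z}[F]\le\phi^W[F]$ for $z\in W'\setminus W$.

By (1), the density of $\phi^{W+z}$ with respect to $\phi^W$ is proportional to $1+(q^{-1}-1)\mathbf 1\{z\nleftrightarrow W\}$. Since $q\le1$, there is $\lambda\in(0,1]$ with
$$\phi^{W+z}[F]=\lambda\,\phi^W[F]+(1-\lambda)\,\phi^W[F\mid z\nleftrightarrow W].\tag{4}$$

Now $K(T,U)$ is a function of $K(W,V\setminus W)$. So we may apply Lemma 3 with $(\emptyset,W,\{z\})$ in the role of $(A,T,Y)$. By Lemma 4, the conditional expectation in (4) is then a convex combination of the numbers $\phi^{W\cup H}[f(K(T,U)^H)]$ with $z\in H$.

Since $K(T,U)^H\subseteq K(T,U\setminus H)$, the inductive hypothesis for $W+z$ bounds each of these numbers by
$$\phi^{W\cup H}[f(K(T,U\setminus H))]\le\phi^{W+z}[f(K(T,U\setminus H))]\le\phi^{W+z}[F].$$
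Substituting in (4) gives $\lambda\,\phi^{W+z}[F]\le\lambda\,\phi^W[F]$. $\square$

PROOF OF LEMMA 2. We prove at the same time that
$$\frac{Z(W'\cup H)}{Z(W')}\le\frac{Z(W\cup H)}{Z(W)}\qquad(W\subseteq W',\ H\cap W'=\emptyset).\tag{5}$$
The induction is of the kind used for lattice gases at negative fugacity [16].

Suppose (5) holds whenever $|V\setminus W|\le m$, as it trivially does for $m=0$. Let $|V\setminus(A\cup T)|\le m$, and take $f=1$ in (3). Replacing $T$ by $T'$ removes some nonnegative terms from the sum, and by (5) does not increase the others. So the lemma holds in this range.

Now let $|V\setminus W|=m+1$ and $y\notin W'$. By (1),
$$Z(W)/Z(W+y)=q+(1-q)\,\phi^{W+y}(y\leftrightarrow W).$$
By the case of the lemma just proved, with $A=Y=\{y\}$, this does not decrease when $W$ is replaced by $W'$. That is (5) for $H=\{y\}$, and general $H$ follows by telescoping. $\square$

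PROOF OF THEOREM 2. We may assume $x\notin Y$. Apply Lemmas 3 and 4 with $A=\emptyset$ and $T=\{x\}$. They show that $\phi[f(K_x)\mid x\nleftrightarrow Y]$ is a convex combination of the numbers $\phi^{H+x}[f(K_x^H)]$. For increasing $f$, Lemma 1 with $U=V\setminus(H+x)$ bounds each of these by $\phi[f(K_x)]$. $\square$

## 3. Proof of Theorem 1

Lemma 1 makes the fully wired measure the worst case for a path that starts from a wired set. We first prove box crossing in this worst case. We then show that, under any boundary condition, there is a long open path from which to start.

We use planar duality in its standard form [10, Section 6.1]: on a connected plane graph with all weights $p$, the dual configuration has the random cluster law on the dual graph, with the same $p$ and $q$. Constants may depend on $q$.

For finite $D\subset\mathbb Z^2$ and $S,T\subseteq\mathbb Z^2$, define the *wired crossing probability* $\kappa_D(S,T)$ as follows. It is $1$ if $S\cap T\cap D\neq\emptyset$. Otherwise, in a large box, wire all vertices outside $U=D\setminus(S\cup T)$, and let $\kappa_D(S,T)$ be the probability that an open path in $D$ joins $S$ to $T$. This is symmetric in $S,T$ and invariant under lattice symmetries. Put
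$$h(a,b)=\kappa_{[0,a]\times[0,b]}(\text{left side},\text{right side}).$$

**LEMMA 5.**

(a) *$\kappa_D(S,T)$ is increasing in each of $D$, $S$ and $T$.*

(b) *$\kappa_D(S,T\cup T')\le\kappa_{D\setminus T'}(S,T)+\kappa_D(S,T')$. In particular, $\kappa_D$ is subadditive in each argument.*

(c) *If every path in $D$ from $S$ to $T$ meets $T'$, then $\kappa_D(S,T)\le\kappa_D(S,T')$.*

(d) *$\kappa_D(S,T)$ is unchanged by deleting from $D$ vertices that cannot be reached from $S$ by a path in $D$ with no interior vertex in $T$.*

(e) *Let $S,T\subseteq D$ be disjoint. Let $\mu$ be the random cluster measure on a finite subgraph of $\mathbb Z^2$ with some vertices identified. Suppose that the subgraph contains every edge meeting $U$ or joining $S$ to $T$, that no vertex of $U$ is identified with another vertex, and that all vertices of $S$ are identified with each other. Then*
$$\mu(\text{an open lattice path in }D\text{ joins }S\text{ to }T)\ge\kappa_D(S,T).$$

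PROOF. Monotonicity in $D$ follows from Lemma 1. Monotonicity in $T$, and hence in $S$, is Lemma 2. Part (b) is the union bound followed by (a), and (c) follows from (a) and (b). Part (d) holds because the edges at different components of $U$ are independent in the wired measure. For (e), apply Lemma 1 with both $T$ and $W$ equal to the single vertex containing $S$, and with $W'$ the complement of $U$. $\square$

In particular $h(a,b)$ decreases in $a$ and increases in $b$. We will often apply (e) after conditioning on other edges. It then suffices that $S$ is wired or lies on a path known to be open.

Next we glue crossings. Let the boundary of a rectangle $R$ be divided into arcs $S,J,X,J'$ in cyclic order, with consecutive arcs sharing an end and $S\cap X=\emptyset$. A *crossing* is a self-avoiding path $\gamma$ in $R$ that meets $S$ exactly in its first vertex and $X$ exactly in its last. Let $\bar\gamma$ be the set of vertices of $R$ that cannot be joined to $J'$ in $R\setminus\gamma$. It contains $\gamma$ and $J$.

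We use the following standard fact [12, Section 2.3]. If there is an open crossing avoiding a prescribed set, then there is one, $\Gamma$, nearest to $J$, and the event $\{\Gamma=\gamma\}$ depends only on edges with both ends in $\bar\gamma$.

Call $(D,T,Y)$ *transverse* if $T,Y\subseteq D$, $Y\subseteq J$, and every vertex of $D\cap R$ that lies in $T$ or has a neighbor in $D\setminus R$ belongs to $J'$. Then the first vertex in $\bar\gamma$ of any path in $D$ from $T$ lies on $\gamma$. So Lemma 5(c),(d) give
$$\kappa_D(T,Y)\le\kappa_{D_\gamma}(T,\gamma),\qquad\text{where } D_\gamma=D\setminus(\bar\gamma\setminus\gamma).\tag{6}$$

**LEMMA 6.** *If $(D,T,Y)$ is transverse, then*
$$\kappa_{R\cup D}(S,T)\ge\tfrac12\,\kappa_R(S,X)\,\kappa_D(T,Y).$$

PROOF. Call the left side $z$. We may assume $S\cap T=\emptyset$, and we work in the measure that defines $z$. By Lemma 5, the probability of an open crossing from $S$ to $X$ avoiding $T$ is at least
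$$\kappa_{R\setminus T}(S,X)\ge\kappa_R(S,X)-\kappa_R(S,T)\ge\kappa_R(S,X)-z.$$
Condition on $\Gamma=\gamma$. By Lemma 5(e) and (6), the wired set $T$ is joined to $\gamma\cup S$ in $D_\gamma$ with probability at least
$$\kappa_{D_\gamma}(T,\gamma\cup S)\ge\kappa_D(T,Y).$$
In that event $T$ is joined to $S$. Hence $z\ge(\kappa_R(S,X)-z)\,\kappa_D(T,Y)$, which gives the lemma. $\square$

Self-duality enters through the next two lemmas. The first is a finite-size criterion in the style of Simon [18].

**LEMMA 7.** *For $n\ge1$, let $v_n$ be the probability that $\Lambda_n\leftrightarrow\partial\Lambda_{2n}$ in $\Lambda_{2n}$ with wired boundary. Then $v_n\ge1/4$.*

PROOF. Let $\phi$ be the free measure on $\Lambda_{10N}$. Consider a box $x+\Lambda_{2n}$ inside $\Lambda_{10N}$, and a vertex $y$ outside this box. Condition on all edges not meeting the interior of the box. If they join $y$ to its boundary, then $y$ becomes one of the boundary vertices in the resulting minor. Lemma 2, with $A=\emptyset$, lets us enlarge this target to the whole boundary. Thus
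$$\phi(x+\Lambda_n\leftrightarrow y)\le v_n\,\phi(x+\partial\Lambda_{2n}\leftrightarrow y)\le v_n\sum_{x'=x+(\pm n,\pm n)}\phi(x'+\Lambda_n\leftrightarrow y).$$
By iteration, two vertices of $\Lambda_{2N}$ at $\ell^\infty$-distance at least $N$ are connected with probability at most $(4v_n)^{\lfloor N/n\rfloor-2}$. The same holds in the dual.

But $[0,N]\times[0,N+1]$ always has either an open vertical crossing or a dual-open horizontal one. So
$$1\le2(N+1)^2(4v_n)^{\lfloor N/n\rfloor-2}$$
for all large $N$, and hence $4v_n\ge1$. $\square$

**LEMMA 8.** (a) *For all $a\ge1$, $h(a+3,a)\le p$.*

(b) *There is $\delta>0$ such that for all $r\ge1$,*
$$\kappa_R(I,\partial'R)\ge6\delta,$$
*where $R=[-12r,12r]\times[0,24r]$, $I=[-r,r]\times\{0\}$, and $\partial'R$ is the union of the left, top and right sides of $R$.*

PROOF. Let $Q=[0,N]\times[0,N+1]$, with bottom side $S$ and top side $T$. In this proof $\phi^W$ refers to the graph $Q$.

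Contract $S$ and $T$ separately, and join them by a new edge $e$ of weight $p$. The resulting plane graph is self-dual, with $e$ corresponding to its own dual edge. So the events "$e$ is open" and "$S$ is joined to $T$ without using $e$" each have probability $1/2$. Given the second event, $e$ is open with probability $p$. Conditioning on $e$ being open therefore gives
$$\phi^{S\cup T}(S\leftrightarrow T)=p.\tag{7}$$
Part (a) follows from Lemma 1 on wiring the two lateral sides as well, with $N=a+2$.

For (b), we must show that the crossing in (7) does not simply run along the free sides. Let $m=24r$ and $N=Mm$, where $M$ is a large constant, and put $B=[m,N-m]\times[m,N+1-m]$. By (7) and Lemma 2,
$$p\le\phi^{S\cup T\cup B}(S\leftrightarrow T)+\phi^{S\cup T\cup B}(S\leftrightarrow B).\tag{8}$$

By Lemma 1, the first term is at most the $\phi^{S\cup T}$-probability of an open path from $S$ to $T$ avoiding $B$. Such a path contains a vertical crossing of the corridor $[0,m-1]\times[m,N+1-m]$ or of its mirror image.

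In the dual graph, the column $x=-1/2$ is a single vertex. Place $k$ disjoint dual translates of $\Lambda_{2m}$ between heights $m$ and $N+1-m$, with their left sides on this column. In each one, consider the event that a dual-open path through its interior joins its left side to its central copy of $\Lambda_m$. By Lemma 1, Lemma 7 and symmetry, this event has probability at least $v_m/4\ge1/16$, whatever happens in the other boxes. Any such path blocks the corridor.

So the first term of (8) is at most $2(15/16)^k$. We fix $k$, and then $M$, to make this at most $p/2$.

In the second term of (8), Lemma 2 lets us enlarge $S$ to $\partial Q\setminus T$. It follows that $\kappa_Q(\partial Q,B)\ge p/2$. Cover $\partial Q$ by $4(12M+1)$ straight segments of length $2r$. By subadditivity, one of them, $I$, satisfies
$$\kappa_Q(I,B)\ge\frac{p}{8(12M+1)}=:6\delta.$$
After a lattice symmetry, $I=[-r,r]\times\{0\}$, $Q\subseteq\{y\ge0\}$ and $B\subseteq\{y\ge24r\}$. Every path in $Q\cup R$ from $I$ to $B$ meets $\partial'R$, so Lemma 5(a),(c),(d) give (b). $\square$

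We now pass to long rectangles. The reflection in Step 2 below goes back to Russo [15] (see also [3, Chapter 3]). The chaining of overlapping arches in Step 3 is as in [8].

**LEMMA 9.** *For each positive integer $\rho$, $\ \inf_{n\ge1}h(\rho n,n)>0$.*

PROOF. Let $R_r=[0,18r]\times[0,24r]$, and put
$$g(r)=\kappa_{R_r}\big([0,8r]\times\{0\},\text{ right side}\big).$$
The point of this definition is that the source lies strictly in the left half of the bottom side.

*Step 1: for each $r$, either $h(18r,24r)\ge\delta$ or $g(r)\ge\delta$.*

Take $R$ and $I$ as in Lemma 8(b). By subadditivity and symmetry, $\kappa_R(I,X)\ge2\delta$, where $X$ is either the top or the right side of $R$. If $X$ is the top, then $h(18r,24r)\ge h(24r,24r)\ge2\delta$.

If $X$ is the right side, regard it as the source and let $T'=\{x<-6r\}$. By Lemma 5(a),(b),(d),
$$2\delta\le\kappa_{R\setminus T'}(X,I)+\kappa_R(X,T')\le g(r)+h(18r,24r).$$

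*Step 2: for each $s\ge1$, we have $g(r)\ge\delta^2/4$ for $r=2s$ or for $r=3s$.*

By Step 1 we may assume $h(36s,48s)\ge\delta$ and $h(54s,72s)\ge\delta$. Let $R=R_{3s}$, let $S=[0,24s]\times\{0\}$, and let $T$ be the right side of $R$. We work in the measure that defines $g(3s)=\kappa_R(S,T)$.

The set $S$ is the left half of the bottom side of $R'=[0,48s]\times[0,36s]$. By symmetry and Lemma 5(b),(e), with probability at least $\delta/2$ there is an open crossing of $R'$ from $S$ to the top. Condition on the leftmost one being $\gamma$, and define $\bar\gamma$ within $R'$.

Let $\theta$ be reflection in the line $y=36s$, and put
$$D=R\setminus\big((\bar\gamma\setminus\gamma)\cup\theta(\bar\gamma\setminus\gamma)\big).$$
A path in $R$ from $T$ first meets $\bar\gamma\cup\theta\bar\gamma$ at a vertex of $\gamma\cup\theta\gamma$, as one sees by folding it into the lower half of $R$. Also, $\bar\gamma\cup\theta\bar\gamma$ contains the left side of $R$. By Lemma 5 and the symmetry of $D$,
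$$\delta\le h(54s,72s)\le\kappa_D(T,\gamma\cup\theta\gamma)\le2\,\kappa_D(T,\gamma\cup S).$$
Since $D\setminus\gamma$ is disjoint from $\bar\gamma$, Lemma 5(e) shows that $T$ is joined to $\gamma\cup S$ with conditional probability at least $\delta/2$. Thus $g(3s)\ge\delta^2/4$.

*Step 3: chaining.*

Take $r$ from Step 2. By subadditivity, some segment $I\subseteq[0,8r]\times\{0\}$ with $r$ vertices has
$$\kappa_{R_r}(I,\text{right side})\ge\delta^2/36.$$
Its mirror image in the line $x=9r$ is a horizontal translate $I+d$, with $d\ge2r$. This translate satisfies the same bound for the left side. By Lemma 6,
$$\kappa_{R_r}(I,I+d)\ge\tfrac12(\delta^2/36)^2=:2\varepsilon.$$

Now let $R=[0,(k+18)r]\times[0,24r]$. For $0\le j<k$, the four segments
$$I,\qquad I+(j+1)r,\qquad I+d+jr,\qquad I+d+(j+1)r$$
are disjoint and lie in this order on the bottom side of $R$. Taking them as $S,Y,X,T$ in Lemma 6, with $D=R$, gives
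$$\kappa_R(I,I+d+(j+1)r)\ge\varepsilon\,\kappa_R(I,I+d+jr).$$
Hence $h(kr,24r)\ge\kappa_R(I,I+d+kr)\ge\varepsilon^{k+1}$.

It follows that $h(2ks,72s)\ge\varepsilon^{k+1}$ for all $k,s\ge1$. This proves the lemma for $n\ge72$, and the finitely many remaining values of $h(\rho n,n)$ are positive. $\square$

A *tube* is a union of a sequence of rectangles of common width, in which consecutive rectangles are perpendicular and overlap in an end square of each, and the others are at distance at least $2$. Its *ends* are the two outer short sides. Attaching one rectangle at a time by Lemma 6, and using Lemma 9, we see that a tube $D$ with ends $T,Y$ satisfies
$$\kappa_D(T,Y)\ge c.\tag{9}$$
Here $c>0$ depends only on $q$ and on bounds for the number of rectangles and their aspect ratios.

It remains to find a starting path. Call an edge of $R$ *inner* if it meets $R\setminus\partial R$. Let $\mathcal M(R)$ be the set of mixtures of random cluster measures on the inner edges, with noncrossing boundary conditions. We need three facts, all immediate from conditioning and duality.

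- Restricting a member of $\mathcal M(R)$ to a smaller rectangle $R'$ gives a member of $\mathcal M(R')$.
- The same holds for the dual configuration and any dual rectangle $R'$ inside $R$.
- The measure $\phi_R^\xi$ restricts to a member of $\mathcal M(R)$. Its dual belongs to $\mathcal M(R^*)$, where $R^*$ is the dual rectangle extending $1/2$ beyond each side of $R$.

**LEMMA 10.** *For each $\mu\in\mathcal M(\Lambda_{7m})$ there is a rectangle $R_0\subseteq\Lambda_{6m}$ with two opposite sides, at distance at least $m$, that are joined by an open path in $R_0$ with probability at least $1/10$.*

PROOF. Let $\nu\in\mathcal M(\Lambda_{6m})$, and put
$$O=[-2m,2m]\times[-5m,5m],\qquad O'=[-m,m]\times[-4m,4m].$$
Consider five rectangles: the four of width $m$ that make up the frame between $\partial O'$ and $\partial O$, and the column $[-m+1,m-1]\times[-5m,5m]$. We claim that the $\nu$-probability that all five are crossed lengthwise is at most $p$.

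Crossings of the first four give an open circuit in the frame surrounding the interior of $O'$. Condition on the outermost such circuit. The measure inside it is then wired.

A vertical crossing of the column contains a path that starts on the circuit at height at most $-4m$, ends on it at height at least $4m$, and otherwise lies strictly inside it. By Lemma 5(a),(d) and Lemma 8(a), this has conditional probability at most
$$\kappa_O(\{y\le-4m\},\{y\ge4m\})=h(8m,4m)\le p.$$
This proves the claim.

Since $p\le1/2$, one of the five crossings fails with probability at least $1/10$. When it fails, there is a dual-open crossing in the other direction, between sides at distance at least $m$. The lemma follows on taking $\nu$ to be the dual of $\mu$, translated by $(1/2,1/2)$. $\square$

PROOF OF THEOREM 1. Given all the other edges, each edge is open with probability bounded away from $0$ and $1$. So we may assume that $n$ is large. Put $m=\lfloor n/100\rfloor$.

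(i) We prove the lower bound for every $\mu\in\mathcal M(R)$, using only inner edges. The upper bound then follows by applying this to top–bottom crossings of $R^*$.

Apply Lemma 10 in a box at the center of $R$. It gives a rectangle $R_0$ that is crossed with probability at least $1/10$. Let $J,J'$ be the other two sides of $R_0$; they have length at least $m$.

Choose two tubes $D_1,D_2$ of width $\lfloor m/3\rfloor$, at distance at least $2$ from each other, as follows. Their initial ends $T_1,T_2$ lie on the left and right sides of $R$, respectively, and otherwise they lie in the interior of $R$. Each meets $R_0$ only in its last rectangle, which enters through $J'$ and ends on $J$. This can be done with a bounded number of rectangles, whose aspect ratios are bounded in terms of $\rho$.

Condition on the crossing of $R_0$ nearest to $J$ being $\gamma$. Both tubes are transverse, so (6) and (9) give
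$$\kappa_{(D_i)_\gamma}(\gamma,T_i)\ge c\qquad(i=1,2).$$
Since $\gamma$ is open, Lemma 5(e) applies with source $\gamma\cap D_1$. It applies again with source $\gamma\cap D_2$ after we condition on the edges of $D_1$. Thus, with probability at least $c^2/10$, the crossing exists and is joined to both $T_1$ and $T_2$. In that event $R$ is crossed from left to right.

(ii) Apply Lemma 10 in a box centered at $(\lfloor3n/2\rfloor,0)$, and condition on $\gamma$ as before. This time use a single tube $D$ in the interior of the annulus. It starts on $J$, leaves $R_0$ through $J'$, goes once around $\Lambda_n$, reenters $R_0$ through $J'$, and ends on $J$.

Let $\gamma_1,\gamma_2$ be the parts of $\gamma$ in the first and last rectangles of $D$. The argument for (6), used at each end of $D$, together with (9), gives $\kappa_{D_\gamma}(\gamma_1,\gamma_2)\ge c$. By Lemma 5(e), with conditional probability at least $c$ an open path in $D$ joins $\gamma_1$ to $\gamma_2$. Together with a segment of $\gamma$, this path winds once around $\Lambda_n$, so an open circuit surrounds $\Lambda_n$.

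The same construction in the dual lattice gives a dual-open circuit in the annulus, which separates $\Lambda_n$ from $\partial\Lambda_{2n}$. $\square$

PROOF OF THE COROLLARY. For the upper bound, reveal the annuli $\Lambda_{2^{j+1}}\setminus\Lambda_{2^j}$ from the outside in, and apply Theorem 1(ii) to each.

For the lower bound, Lemma 5(e) with $S=\{0\}$ shows that the probability is at least $\kappa_{\Lambda_n}(0,\partial\Lambda_n)$. By subadditivity over the $n+1$ vertices of the left side of an $n\times n$ square, this is at least $h(n,n)/(n+1)$. Now use Lemma 9. $\square$

## 4. Questions for further investigation

**A.** For $0<q<1$ the interfaces of the self-dual model are expected to converge to SLE, with parameter $4\pi/\arccos(-\sqrt q/2)\in(6,8)$. A natural next step is to extend Theorem 1 to domains with rough boundaries, with bounds depending only on extremal length. Lemma 5 already applies to arbitrary domains. What is missing is a version of (9) for arbitrary regions between two wired arcs.

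**B.** For $q\ge1$, uniform crossing estimates imply that the influence of the boundary condition decays polynomially. The usual proof couples two boundary conditions monotonically until they share a circuit. Lemma 1 compares only the clusters of a wired set, so that proof does not carry over directly. Does polynomial mixing hold for all $q\in(0,1)$?

**C.** Apply Theorem 2 in $G-e$, where $e=xy$, with $Y=\{y\}$. It shows that $e$ is negatively correlated with every other edge at $x$. In the limit of uniform forests this was recently proved by Purbhoo [14], using stable polynomials. For disjoint edges our argument gives no such conclusion; see [4, 14, 19] for partial results. It would be interesting to know which other events are positively correlated with all increasing functions of $K_x$, and which of the resulting inequalities pass to the fuzzy Potts spins.

## References

[1] Beffara, V. and Duminil-Copin, H. (2012). The self-dual point of the two-dimensional random-cluster model is critical for $q\ge1$. *Probab. Theory Related Fields* **153** 511–542.

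[2] Beffara, V. and Gayet, D. (2017). Percolation without FKG. arXiv:1710.10644.

[3] Bollobás, B. and Riordan, O. (2006). *Percolation*. Cambridge Univ. Press.

[4] Çiçeksiz, R. A. and Ravichandran, M. (2026). Negative correlations for forests and the $q<1$ random cluster model. arXiv:2610.00549.

[5] Duminil-Copin, H., Gagnebin, M., Harel, M., Manolescu, I. and Tassion, V. (2021). Discontinuity of the phase transition for the planar random-cluster and Potts models with $q>4$. *Ann. Sci. Éc. Norm. Supér.* **54** 1363–1413.

[6] Duminil-Copin, H., Hongler, C. and Nolin, P. (2011). Connection probabilities and RSW-type bounds for the two-dimensional FK Ising model. *Comm. Pure Appl. Math.* **64** 1165–1198.

[7] Duminil-Copin, H., Sidoravicius, V. and Tassion, V. (2017). Continuity of the phase transition for planar random-cluster and Potts models with $1\le q\le4$. *Comm. Math. Phys.* **349** 47–107.

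[8] Duminil-Copin, H. and Tassion, V. (2020). Renormalization of crossing probabilities in the planar random-cluster model. *Mosc. Math. J.* **20** 711–740.

[9] Gorodezky, I. and Pak, I. (2014). Generalized loop-erased random walks and approximate reachability. *Random Structures Algorithms* **44** 201–223.

[10] Grimmett, G. (2006). *The Random-Cluster Model*. Springer, Berlin.

[11] Kahn, J. and Weininger, N. (2007). Positive association in the fractional fuzzy Potts model. *Ann. Probab.* **35** 2038–2043.

[12] Kesten, H. (1982). *Percolation Theory for Mathematicians*. Birkhäuser, Boston.

[13] Köhler-Schindler, L. and Tassion, V. (2023). Crossing probabilities for planar percolation. *Duke Math. J.* **172** 809–838.

[14] Purbhoo, K. (2026). Negative correlation for spanning forests. arXiv:2612.21051.

[15] Russo, L. (1978). A note on percolation. *Z. Wahrsch. Verw. Gebiete* **43** 39–48.

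[16] Scott, A. D. and Sokal, A. D. (2005). The repulsive lattice gas, the independent-set polynomial, and the Lovász local lemma. *J. Stat. Phys.* **118** 1151–1261.

[17] Seymour, P. D. and Welsh, D. J. A. (1978). Percolation probabilities on the square lattice. *Ann. Discrete Math.* **3** 227–245.

[18] Simon, B. (1980). Correlation inequalities and the decay of correlations in ferromagnets. *Comm. Math. Phys.* **77** 111–126.

[19] Tang, P. and Zhang, Z. (2026). Pairwise correlation bounds for the random-cluster model with cluster weight at most one. arXiv:2611.11993.

[20] Wilson, D. B. (1996). Generating random spanning trees more quickly than the cover time. In *Proc. 28th ACM Symposium on Theory of Computing* 296–303.
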